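\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\PCTSP}{\mathsf{PC^{TSP}}}
\newcommand{\PCSTP}{\mathsf{PC^{STP}}}
\newcommand{\PCX}{\mathsf{PC^X}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\vc}{\mathsf{vc}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title{A Deterministic Gap-ETH-Tight Approximation Scheme for\\ Prize Collecting TSP and Steiner Tree in Doubling Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
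\maketitle

\begin{abstract}
For every fixed $k>1$, we give a deterministic $(1+\eps)$-approximation for the prize collecting traveling salesman and Steiner tree problems in $n$-point metrics of doubling dimension at most $k$, with running time $2^{O(1/\eps^{k-1})}n+O(n\log n)$. The previous scheme, due to Chan, Jiang and Jiang, is randomized and takes time $n^{2^{O(k)}}\exp(\sqrt{\log n}\cdot(k/\eps)^{O(k)})$. Our bound also improves the best bounds for ordinary TSP and Steiner tree in doubling metrics.

The algorithm uses only that a $\rho$-packing in a ball of radius $R$ has $O((R/\rho)^k)$ points. For this class of metrics and every real $k>1$, we show that the dependence on $\eps$ is optimal under the Gap Exponential Time Hypothesis. The method also gives polynomial-time approximation schemes for the quota versions of both problems.
\end{abstract}

\section{Introduction}

In a prize collecting problem, a network may leave out any terminal by paying its penalty. The objective is the length of the network plus the penalties paid. The network is a tour in the prize collecting traveling salesman problem ($\PCTSP$) and a tree in the prize collecting Steiner tree problem ($\PCSTP$). Following~\cite{CJJ}, we write $\PCX$ for either one. Very large penalties give back ordinary TSP and Steiner tree.

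\para{General Metrics.}
The model goes back to Balas~\cite{Balas}, whose version also asks the tour to collect a quota of reward. Both problems are APX-hard. Goemans and Williamson~\cite{GW} gave $2$-approximations, and the ratio for $\PCTSP$ has recently dropped below $1.556$~\cite{Li}.

\para{Euclidean Spaces.}
After the approximation schemes of Arora~\cite{Arora}, Mitchell~\cite{Mitchell}, and Rao and Smith~\cite{RS}, the dependence on $\eps$ was settled by Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW}. They gave randomized schemes for TSP and Steiner tree in $\mathbb{R}^k$ with running time $2^{O(1/\eps^{k-1})}n+\mathrm{poly}(1/\eps)\,n\log n$, and a matching lower bound for TSP under the Gap Exponential Time Hypothesis (Gap-ETH). Derandomizing their schemes costs a factor $n^k$. M\"omke and Zhou~\cite{MZ} obtained randomized time $2^{O(1/\eps^{k-1})}n$ for TSP in a model with the floor function. Tight schemes for hyperbolic and doubling spaces were posed as open problems in~\cite{KNW}; the hyperbolic case was solved in~\cite{KOSW}.

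\para{Doubling Metrics.}
A metric has doubling dimension at most $k$ if each ball is contained in a union of $2^k$ balls of half its radius. For TSP in such metrics, Talwar~\cite{Talwar} gave a quasi-polynomial scheme, Bartal, Gottlieb and Krauthgamer~\cite{BGK} a polynomial one, and Gottlieb~\cite{Gottlieb} a near-linear one. The best bound we know is $2^{(k/\eps)^{O(k)}}n+\eps^{-O(k)}n\log n$, by Banerjee, Bartal, Gottlieb and Hovav~\cite{BBGH}. For Steiner tree, Bartal and Gottlieb~\cite{BG} obtained time $n(\log n)^{(1/\eps)^{O(k^2)}}$; see also~\cite{BBGH}. None of these bounds determines the power of $1/\eps$ in the exponent.

The work closest to ours is that of Chan, Jiang and Jiang~\cite{CJJ}. Their randomized scheme for $\PCX$ runs in time $n^{2^{O(k)}}\exp(\sqrt{\log n}\cdot(k/\eps)^{O(k)})$, and we know of no later improvement. For problems with a quota we know only of quasi-polynomial schemes; see~\cite{Talwar,RenS}.

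\para{Our Contributions.}
A \emph{$\rho$-packing} is a set whose pairwise distances exceed $\rho$. We use the dimension only through the following condition:
\begin{equation}\label{eq:pack}
\text{for all $R\ge\rho>0$, a $\rho$-packing in a ball of radius $R$ has at most $\kappa(R/\rho)^k$ points.}
\end{equation}
Doubling dimension at most $k$ implies~\eqref{eq:pack} with $\kappa=4^k$. Subsets of a $k$-dimensional normed space satisfy it too, with the same exponent $k$.

\begin{theorem}\label{thm:main}
Fix reals $k>1$ and $\kappa\ge1$. There is a deterministic algorithm that, given $0<\eps<1$ and a $\PCX$ instance on an $n$-point metric satisfying~\eqref{eq:pack}, returns a $(1+\eps)$-approximate solution in time
\[ 2^{O(1/\eps^{k-1})}\cdot n+O(n\log n). \]
In particular, this holds for metrics of doubling dimension at most $k$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Assume Gap-ETH. There is a constant $\kappa$ such that, for every real $k>1$, neither TSP nor Steiner tree has an approximation scheme with running time $2^{o(1/\eps^{k-1})}n^{O(1)}$ on metrics satisfying~\eqref{eq:pack}.
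\end{theorem}

So the dependence on $\eps$ is optimal over the whole range of $k$. The term $n\log n$ is needed in the algebraic computation tree model, already for Euclidean TSP~\cite{DKS}. To our knowledge, Theorem~\ref{thm:main} is the first deterministic near-linear scheme with the optimal dependence on $\eps$ even for Euclidean TSP.

\begin{corollary}\label{cor:quota}
Suppose in addition that points carry non-negative integer rewards, and that a solution must visit points of total reward at least $q\ge1$. Then a $(1+\eps)$-approximation can be found deterministically in time $2^{O(1/\eps^{k-1})}nq^2+O(n\log n)$.
\end{corollary}

With unit rewards and no penalties, this covers the shortest tour or tree through $q$ points, commonly called $k$-TSP and $k$-MST.

Three remarks delimit these statements.
\begin{compactitem}
\item Hidden constants depend on $k$ and $\kappa$. We claim nothing when $k$ grows with $n$.
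\item Our $n$ counts terminals and candidate Steiner points, whereas in~\cite{CJJ} it counts the terminals $T$ only. For $\PCTSP$ this makes no difference, as non-terminals can be deleted. For $\PCSTP$ in the oracle model of~\cite{CJJ}, their discretization followed by Theorem~\ref{thm:main} takes time $2^{O(1/\eps^{k-1})}|T|^{O(k)}$.
\item Tightness refers to the class~\eqref{eq:pack}. In terms of the covering definition, the hard instances have doubling dimension at most $k+\log_2\kappa$.
\end{compactitem}

\para{Technical Issues.}
A dynamic program over a hierarchical decomposition must record, for each cluster, the \emph{portals} at which the solution leaves it. We can afford $O(M)$ bits for this on average, where $M:=\eps^{1-k}$. A random sphere of radius $r$ meets $O(M)$ cells of size $\eps r$, so rounding crossings to such cells fits the budget. However, it loses an $\eps$ fraction of the length at each of $\log n$ scales.

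Sparsity-sensitive patching~\cite{KNW} rounds more finely when there are fewer crossings, and we adopt this principle. Its analysis uses that cell boundaries lie in a common family of hyperplanes, which a doubling metric lacks. Moreover, a long isolated path crosses sparsely at all scales. Earlier work locates such a path using a light spanner or an approximate tour of the terminals. In our setting these can be far heavier than the optimum.

\para{Our Approach.} There are three ingredients.
\begin{compactitem}
\item[1.] \textbf{Precision from point counts.} Spheres avoid the most populous small cell of every nearby cell. If $m$ nearby points remain, we round to relative precision $\eps/\log^3(m+2)$. As in the heavy path decomposition~\cite{ST}, the values of $m$ seen by one point grow geometrically, so the errors sum to $O(\eps)$. Large values of $m$ are rare, so the total work is linear. No light spanner is needed.
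\item[2.] \textbf{Coarse rounding where the solution is crowded.} Where the solution has many strands, we round coarsely. A potential function, the one-dimensional Hausdorff content from geometric measure theory, bounds the cost with no factor for the number of scales.
\item[3.] \textbf{Steering spheres away from earlier portals.} A cluster may inherit portals from many larger spheres. We choose each sphere to miss the places where portals have accumulated.
\end{compactitem}
These choices depend on the unknown optimum, so the dynamic program guesses the radii, an idea from~\cite{BGK}. Our cuts are unions of small cells. This gives clusters short descriptions, a property also sought in~\cite{BG,BBGH}, and lets us try every radius. Randomness appears only in the analysis. Defining portals through a net tree is taken from~\cite{CJJ}. Connectivity is handled by the rank-based method~\cite{BCKN}, as in~\cite{dBBKK,KNW}.

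\para{Paper Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:space} defines the search space, and Section~\ref{sec:sparse} studies the sparsity of an optimal solution. Section~\ref{sec:struct} shows that the search space contains a near-optimal solution, and Section~\ref{sec:dp} finds one. Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

Let $(X,d)$ be an $n$-point metric satisfying~\eqref{eq:pack}; its subsets satisfy~\eqref{eq:pack} as well. Balls $B(x,r)$ are closed, logarithms are binary, and $z_+:=\max\{z,0\}$. Distance queries and arithmetic operations take unit time. We set
\[ h:=\lceil\kappa 16^k\rceil\ge16 . \]
It suffices to achieve ratio $1+O(\eps)$, so we assume that $\eps=2^{-g}$ for an integer $g\ge h$. Recall that $M=\eps^{1-k}$. Since $k>1$, we have $g^2=O(M)$.

\para{Problem Definition.}
The penalty function $\pi:X\to\mathbb{R}_{\ge0}$ is zero on non-terminals. A solution is a connected multigraph $F$ with $\emptyset\ne V(F)\subseteq X$. For $\PCTSP$, all its degrees must be even. An edge $e=\{x,y\}$ has weight $w(e)=d(x,y)$, and the cost of $F$ is $w(F)+\pi(X\setminus V(F))$. Shortcutting, or taking a spanning tree, turns a solution into a tour or a tree on the same vertices at no extra cost.

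\para{Rescaling the Instance.}
Compute a $2$-spanner with $O(n)$ edges deterministically in time $O(n\log n)$~\cite{GR}, and take its minimum spanning tree. A \emph{$t$-component} is a component of the forest of tree edges of weight at most $t$. Points at distance at most $t/2$ lie in the same $t$-component. Kruskal's algorithm yields
\[ \beta:=\min\{t+\pi(X\setminus U): t\ge0,\ U\text{ a $t$-component}\}. \]
Doubling the tree on $U$ shows $\OPT\le2n\beta$. Taking $t$ to be twice the weight of an optimal solution shows $\beta\le2\OPT$. If $\beta=0$, a single point is optimal.

Otherwise, an optimal solution lies in one $4n\beta$-component, of diameter at most $4n^2\beta$. We solve each such component separately and return the solution that is cheapest for the whole instance. Before doing so, we merge every $(\eps\beta/n^2)$-component into one of its points, adding up the penalties. Some optimal solution has at most $n$ edges, so merging increases its weight by at most $2\eps\beta$. Undoing the merging, by adding doubled tree edges, also costs at most $2\eps\beta$. The remaining points are more than $\eps\beta/(2n^2)$ apart. After scaling, we may therefore assume that all non-zero distances exceed $10$ and are $O(n^4/\eps)$.

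\para{Hierarchical Nets.}
For each integer $i$, let $N_i$ be a maximal $2^i$-packing of $X$, with $N_{i+1}\subseteq N_i$. Then $N_i=X$ for $i\le0$, and $|N_L|=1$ for some positive $L=O(\log(n/\eps))$. By~\eqref{eq:pack},
\begin{equation}\label{eq:h}
\text{a ball of radius $16\cdot2^i$ contains at most $h$ points of $N_i$.}
\end{equation}
A \emph{node} is a pair $Q=(u,i)$ with $u\in N_i$; it has \emph{center} $u$ and \emph{height} $i$. Its parent is $(u',i+1)$, where $u'$ is a nearest point of $N_{i+1}$ to $u$. A node has at most $h$ children. Put $a_i(x):=x$ for $i\le 0$, and for $i>0$ let $a_i(x)$ be the center of the height-$i$ ancestor of $(x,0)$. Then $d(a_l(x),a_i(x))\le2^{i+1}$ for all $l\le i$.

The \emph{cell} of $Q=(u,i)$ is $X_Q:=\{x:a_i(x)=u\}$. It contains $u$ and lies in $B(u,2^{i+1})$. We regard a cell as carrying the height of its node. The \emph{zone} $Z_Q$ is the union of the height-$i$ cells that meet $B(u,5\cdot2^i)$. It consists of at most $h$ such cells and lies in $B(u,9\cdot2^i)$. A point lies in at most $h$ zones of each height.

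The nets, together with each node's list of nodes of equal height within distance $40\cdot2^i$, can be built from the top down in time $O(nL)$. At each height, a point need only be compared with the $O(1)$ new net points attached to the neighbors of its nearest old net point.

From now on, the letter $Q$, with or without primes, denotes a node of height between $0$ and $L$. A node of height $i-j$ has \emph{depth} $j$ relative to $Q=(u,i)$.

\subsection{Overview}
We define a family of \emph{layouts}. A layout is a hierarchy of clusters with portals and edges, in which every cluster and portal set has a short description. The family depends only on the metric and $\eps$. Theorem~\ref{thm:struct} shows that for \emph{every} set $V\subseteq X$, some layout connects exactly $V$ almost as cheaply as the best tour or spanning tree of $V$. Penalties and rewards therefore matter only in the dynamic program, which finds a cheapest layout.

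\section{Precision Estimator and the Search Space}\label{sec:space}

\para{Defining the Precision.}
For each node of height $i$, fix a largest cell among those of its descendants of height $i-h$, and call that cell \emph{dominant}. All other cells are \emph{minor}. A minor cell has at most half as many points as its ancestor $h$ heights above. For $Q=(u,i)$, let $Y_Q$ be the union of the minor cells of height $i-h$ in $Z_Q$, and set
\[ m_Q:=|Y_Q|,\qquad J_Q:=g+\lceil3\log\log(m_Q+2)\rceil . \]

\begin{lemma}[Precision Estimator]\label{lem:precision}
\emph{(a)} For every $x\in X$, $\sum_{Q:x\in Y_Q}\log^{-2}(m_Q+2)=O(1)$. \emph{(b)} $\sum_Q\sqrt{m_Q}=O(n)$.
\end{lemma}
\begin{proof}
List the minor cells containing $x$ by increasing height, with sizes $s_1,s_2,\dots$. Then $s_{t+h}\ge2s_t$. The $t$-th cell is a constituent of $Y_Q$ for at most $h$ nodes $Q$, and these have $m_Q\ge s_t\ge2^{\lfloor(t-1)/h\rfloor}$. This gives~(a).

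The same inequality shows that each point lies in at most $h$ minor cells with size in $[2^t,2^{t+1})$. So there are at most $hn/2^t$ such cells. By subadditivity of the square root, the sum in~(b) is at most $h\sum_{t\ge0}(hn/2^t)2^{(t+1)/2}=O(n)$.
\end{proof}

\para{Cuts.}
Let $Q=(u,i)$ and $J=J_Q$. The \emph{radii} of $Q$ are the numbers $(3+t2^{-J})2^i$ for $t=0,\dots,2^J-1$. A radius $\rho$ defines the \emph{cut}
\[ S(Q,\rho):=\{x: d(u,a_{i-J}(x))\le\rho\}, \]
which is a union of cells of height $i-J$. The cut \emph{separates} two points if it contains exactly one of them. The \emph{margin} of a point $x$ is $|d(u,x)-\rho|$.

\begin{fact}\label{fact:cut}
\begin{compactitem}
\item[(i)] $X_Q\subseteq S(Q,\rho)\subseteq B(u,5\cdot2^i)$.
\item[(ii)] If the cut separates $x$ and $y$, then both have margin at most $d(x,y)+2^{i-J+1}$.
\item[(iii)] Let $j\le J$, and let $U$ have diameter at most $4\cdot2^{i-j}$. The fraction of radii for which some point of $U$ has margin at most $\alpha2^{i-j}$ is at most $(2\alpha+5)2^{-j}$.
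\end{compactitem}
\end{fact}
\begin{proof}
Items (i) and (ii) follow from $d(x,a_{i-J}(x))\le2^{i-J+1}$. The radii in (iii) lie in an interval of length $(2\alpha+4)2^{i-j}$, so there are at most $(2\alpha+4)2^{J-j}+1$ of them.
\end{proof}

\para{Active Nodes.}
A node $Q=(u,i)$ is \emph{active} if $i=0$ or $Z_Q$ contains two cells of height $i-h-1$. If $Q$ is inactive, then $Z_Q=X_Q$ and $Q$ has one child. An active node $Q'$ is a \emph{successor} of an active node $Q$ if the lowest active proper ancestor of $Q'$ has the height of $Q$ and has its cell in $Z_Q$. An active node has at most $h^2$ successors and is a successor of at most $h$ nodes.

We say that $Q'=(u',i')$ \emph{reaches} $Q=(u,i)$ if $i\le i'\le i+3J_{Q'}$ and $d(u,u')\le30\cdot2^{i'}$. Let
\[ K_Q:=\max\{J_{Q'}: Q'\text{ reaches }Q\}\ge g . \]
Then $O(K_Q)$ nodes reach $Q$, and $Q'$ reaches $2^{O(J_{Q'})}$ nodes.

\begin{lemma}\label{lem:sum}
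For every constant $c$, $\sum_{Q\text{ active}}2^{cK_Q^2}\le2^{O(M)}n$.
\end{lemma}
\begin{proof}
There are $O(n)$ active nodes. Indeed, if $(u,i)$ is active and $i>0$, then $B(u,9\cdot2^i)$ contains two points of $N_{i-h-1}$. One of them is not in $N_{i+5}$, and we charge the node to it. A point is charged at $O(1)$ heights, at most $h$ times at each.

The active nodes with $K_Q=g$ thus contribute $2^{O(g^2)}n$. For every other node, $K_Q=J_{Q'}$ for some $Q'$ that reaches it and has $m_{Q'}\ge1$. One such $Q'$ accounts for a total of at most
\[ 2^{O(J_{Q'}^2)}\le2^{O(g^2)}\,2^{O((\log\log(m_{Q'}+2))^2)}\le2^{O(g^2)}\sqrt{m_{Q'}} . \]
Now apply Lemma~\ref{lem:precision}(b) and $g^2=O(M)$.
\end{proof}

\begin{definition}[Label]\label{def:label}
A \emph{label} is a triple $(Q,C,P)$, where $Q=(u,i)$ is active and the following hold.
\begin{compactitem}
\item The \emph{cluster} $C$ has the form $Z\cap\bigcap_{Q'\text{ reaches }Q}T_{Q'}$. Here $Z$ is a union of height-$i$ cells in $Z_Q$, and each $T_{Q'}$ is a cut of $Q'$ or the complement of one.
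\item The \emph{portal set} $P$ consists of centers of some nodes of a set $D$ with $|D|\le c_0(M+K_Q^2)$. The nodes of $D$ have height at most $i$ and cells in $Z_Q$, and $D$ contains the parent of each of its nodes of height less than $i$.
\end{compactitem}
The constant $c_0=c_0(k,\kappa)$ is fixed in Lemma~\ref{lem:labels}.
\end{definition}

There are $2^{O(K_Q^2)}$ choices for $C$. The pair $(D,P)$ is described by $h$ bits for the nodes of height $i$ and by $h+1$ bits per node of $D$, which list its children in $D$ and say whether its center is taken. Hence $Q$ has $2^{O(M+K_Q^2)}$ labels.

\begin{definition}[Layout]\label{def:layout}
A \emph{layout} is a rooted tree whose vertices, called \emph{parts}, carry labels.
\begin{compactitem}
\item A part whose node is $(x,0)$ is a leaf and has $C=\{x\}$. The layout \emph{claims} $x$ if this part has $P=\{x\}$.
\item Any other part, with label $(Q,C,P)$, has at most $2^h$ children. Their nodes are successors of $Q$, and their clusters partition $C$.
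\item The \emph{bag} of a part is the union of its own portal set and those of its children. The part owns a multiset of edges on its bag, called \emph{links}, each of multiplicity at most two.
\end{compactitem}
The \emph{graph} of the layout consists of a separate copy of every bag with its links, where each non-root part is glued to its parent along its portal set. The layout is \emph{feasible} if this graph is non-empty and connected and, for $\PCTSP$, has only even degrees. Its \emph{weight} is the total weight of its links. Its \emph{cost} is its weight plus the penalties of all unclaimed points of $X$.
\end{definition}

Identifying all copies of each point turns a feasible layout into a solution of the same weight that visits all claimed points.

\section{Sparsity of an Optimal Solution}\label{sec:sparse}

In this section and the next, fix $V\subseteq X$ with $|V|\ge2$. Let $F$ be a minimum spanning tree of $V$ (for $\PCSTP$) or a shortest tour of $V$ (for $\PCTSP$), and let $W:=w(F)$. We begin with a form of the well-known packing property of optimal networks; compare~\cite{dBBKK}.

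\begin{lemma}[Few Edges of Each Scale]\label{lem:edges}
For each integer $l$, only $O(1)$ edges of $F$ with weight in $(2^{l-1},2^l]$ have an endpoint in a given ball of radius $O(2^l)$.
\end{lemma}
\begin{proof}
Orient the edges, along the tour if $F$ is a tour. It suffices to show that distinct edges $(x,y)$ and $(x',y')$ in this weight range cannot have both $a_{l-3}(x)=a_{l-3}(x')$ and $a_{l-3}(y)=a_{l-3}(y')$. If they did, then $d(x,x'),d(y,y')\le2^{l-1}$. A tour would be shortened by exchanging the two edges for $\{x,x'\}$ and $\{y,y'\}$. In a tree, one of these two pairs would reconnect the components of $F-\{x,y\}$ more cheaply.
\end{proof}

A node is \emph{occupied} if its cell meets $V$. Let $A:=24h$. For $s\ge1$, an occupied node of height $l$ is \emph{$s$-crowded} if its ancestor of height $l+s$ has more than $A2^s$ occupied descendants of height $l$.

\begin{lemma}[Crowding]\label{lem:crowd}
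Let $\gamma_l$ be the number of $s$-crowded nodes of height $l$. Then $\sum_l\gamma_l2^l\le2hsW$.
\end{lemma}
\begin{proof}
No node is $1$-crowded, so let $s\ge2$. Embed $X$ isometrically in $\ell_\infty^n$, and let $\Gamma$ be the connected set obtained by drawing the edges of $F$ as segments. Let $\Phi_l$ be the infimum of the sum of diameters, over all finite covers of $\Gamma$ by sets of diameter at most $12\cdot2^l$. Then $0\le\Phi_l\le W$. We show that
\begin{equation}\label{eq:drop}
\Phi_{l+s}\le\Phi_l-\gamma_l2^l/(2h).
\end{equation}
The lemma follows by telescoping within each residue class modulo $s$.

Take a cover as in the definition of $\Phi_l$. For each $s$-crowded node $v$ of height $l$, choose $x_v\in V\cap X_v$, and let $B_v$ be the ball of radius $2^l$ around $x_v$ in $\ell_\infty^n$. More than $h$ nodes of height $l$ are then occupied, so $\Gamma\not\subseteq B_v$ by~\eqref{eq:h}. As $\Gamma$ is connected, the distance from $x_v$ takes every value in $[0,2^l]$ on $\Gamma$. Hence the sets of the cover that meet $B_v$ have total diameter at least $2^l$. By~\eqref{eq:h}, one set meets at most $h$ of the balls $B_v$.

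Remove all sets that meet some $B_v$. This saves at least $\gamma_l2^l/h$. Every removed set lies within distance $13\cdot2^l+2\cdot2^{l+s}\le6\cdot2^{l+s}$ of the center of the height-$(l+s)$ ancestor of some $v$. There are at most $\gamma_l/(A2^s)$ such ancestors. Add a ball of radius $6\cdot2^{l+s}$ around each, at total cost at most $12\gamma_l2^l/A=\gamma_l2^l/(2h)$. The result is a cover as in the definition of $\Phi_{l+s}$, which proves~\eqref{eq:drop}.
\end{proof}

\para{Stopping Depth.}
Fix $Q=(u,i)$. For $j\ge0$, let $t_j=t_j(Q)$ be $2^{-j}$ times the number of occupied nodes of depth $j$ with cells in $Z_Q$. This estimates how many of them a random sphere meets. By~\eqref{eq:pack}, $t_j=O(2^{(k-1)j})$. Define $j^*_Q$ as the least $j$ with
\[ g<j<J_Q\quad\text{and}\quad t_j>2A\,t_{(2g-j)_+}, \]
and put $j^*_Q:=J_Q$ if there is no such $j$. The next lemma says that the crossings are cheap to describe down to depth $j_Q^*$, and cheap to round below it.

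\begin{lemma}[Stopping Depth]\label{lem:stop}
\begin{compactitem}
\item[(a)] For every $Q$, $\sum_{j=0}^{j^*_Q}(1+(g-j)_+)\,t_j=O(M+J_Q)$.
\item[(b)] $\sum_{Q=(u,i)}\ \sum_{j^*_Q\le j<J_Q}2^{i-j}t_j(Q)=O(\eps W)$.
\end{compactitem}
\end{lemma}
\begin{proof}
Write $j^*=j_Q^*$. For $j\le g$ we have $t_j=O(M2^{-(k-1)(g-j)})$. For $g<j<j^*$ the stopping rule gives $t_j=O(1+M2^{-(k-1)(j-g)})$. Also $t_{j^*}\le h\,t_{j^*-1}$. Since $k>1$, these bounds sum to~(a).

For $1\le s\le j$, let $c_{j,s}=c_{j,s}(Q)$ be $2^{-j}$ times the number of $s$-crowded nodes of depth $j$ with cells in $Z_Q$. The definition of crowding and Lemma~\ref{lem:crowd} give
\[ t_j\le A\,t_{j-s}+c_{j,s},\qquad \sum_{Q=(u,i)}2^ic_{j,s}(Q)=O(sW). \]
Suppose $j^*<J_Q$, and put $s^*:=j^*-(2g-j^*)_+\le2(j^*-g)$. The first inequality and the stopping rule give $t_{j^*}\le2c_{j^*,s^*}$. For $j>j^*$ we then get $t_j\le2Ac_{j^*,s^*}+c_{j,j-j^*}$. Therefore
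\[ \sum_{j^*\le j<J_Q}2^{-j}t_j\le O(1)\sum_{j>g}2^{-j}\sum_{s=1}^{\min\{j,\,2(j-g)\}}c_{j,s}(Q). \]
Multiplying by $2^i$ and summing over $Q$ gives $O(W)\sum_{j>g}2^{-j}(j-g)^2=O(\eps W)$.
\end{proof}

\section{Hierarchical Decomposition and the Structural Theorem}\label{sec:struct}

\begin{theorem}[Structural Property]\label{thm:struct}
There is a feasible layout that claims exactly $V$ and has weight at most $(1+O(\eps))W$.
\end{theorem}

We construct a random layout and bound its expected weight.

\subsection{Choosing the Cuts}

\para{Portal Depths.}
Fix $Q=(u,i)$, and write $J=J_Q$ and $j^*=j^*_Q$. For an edge $e$ of $F$, let $j(e)$ be the integer with $2^{i-j(e)-1}<w(e)\le2^{i-j(e)}$. Call $e$ \emph{short} if $j(e)\ge j^*$, and \emph{long} otherwise. Its \emph{portal depth} is
\[ p(e):=\begin{cases} j^* & \text{if $e$ is short},\\ g+|j(e)-g| & \text{if $e$ is long}.\end{cases} \]
All these notions are relative to $Q$. If $j(e)\ge-5$, then $g\le p(e)\le3J$.

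Given a radius $\rho$ and $j\ge h$, let $\cB_j$ be the set of nodes of depth $j$ whose cell contains a point of $V$ with margin at most $3\cdot2^{i-\min\{j,J\}}$. These cells lie in $Z_Q$. By Fact~\ref{fact:cut}(ii), if $x$ is an endpoint of an edge $e$ separated by the cut, then
\begin{equation}\label{eq:inB}
(a_{i-j}(x),i-j)\in\cB_j\qquad\text{for all } h\le j\le j(e).
\end{equation}
The \emph{trace} $D(Q,\rho)$ is the set of nodes $(a_{i-j}(x),i-j)$, where $x$ is an endpoint of a separated edge $e$ with $j(e)\ge h$, and $h\le j\le p(e)$. The center of any node in the trace has margin at most $5\cdot2^{i-h}$, and so lies in $B(u,5\cdot2^i)$.

\begin{lemma}\label{lem:trace}
There is a constant $c_1$ such that at least three quarters of the radii of $Q$ satisfy $|D(Q,\rho)|\le c_1(M+J_Q)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:inB}, the nodes contributed by a short edge lie in $\cB_h\cup\dots\cup\cB_{j^*}$. The same holds for a long edge, apart from $p(e)-j(e)=2(g-j(e))_+$ nodes per endpoint. By Lemma~\ref{lem:edges}, only $O(|\cB_j|)$ separated edges have $j(e)=j$. Thus $|D(Q,\rho)|=O(\sum_{j=h}^{j^*}(1+(g-j)_+)|\cB_j|)$. For $j\le J$, the average of $|\cB_j|$ over all radii is $O(t_j)$, by Fact~\ref{fact:cut}(iii). Apply Lemma~\ref{lem:stop}(a) and Markov's inequality.
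\end{proof}

\para{Good Radii.}
Fix a point $x_0\in V$. We choose radii $\rho_Q$ one node at a time, by decreasing height. Once $\rho_Q$ is chosen, let $\mu_Q$ be the measure on $X$ in which each node of $D(Q,\rho_Q)$ puts mass $1/(c_1(M+J_Q))$ on its center. Let $\nu_i$ be the sum of $\mu_Q$ over all $Q$ of height at least $i$, so that $\nu_i=0$ for $i>L$. A point $x$ is \emph{heavy at height $i$} if $\nu_{i+1}(B(x,2^{i-h}))>h$.

A radius of $Q=(u,i)$ \emph{avoids} a set if all points of the set have margin greater than $8\cdot2^{i-h}$. A radius $\rho$ is \emph{good} if:
\begin{compactitem}
\item[(G1)] it avoids $x_0$ and all dominant cells of height $i-h$ in $Z_Q$;
\item[(G2)] it avoids all points that are heavy at height $i$;
\item[(G3)] $|D(Q,\rho)|\le c_1(M+J_Q)$.
\end{compactitem}
We choose $\rho_Q$ uniformly among the good radii. By (G3), $\mu_Q$ has total mass at most $1$.

\begin{lemma}[Bounded Load]\label{lem:load}
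Whatever the earlier choices, at least half of the radii of each node are good. Moreover, $\nu_i(B(x,8\cdot2^i))\le3h^2$ for all $x\in X$ and $i\ge0$.
\end{lemma}
\begin{proof}
We use downward induction on $i$, with the additional claim
\begin{equation}\label{eq:inv}
\nu_i(B(x,2^{i-h}))\le2h\quad\text{for all }x .
\end{equation}
By~\eqref{eq:h}, the ball $B(x,8\cdot2^i)$ is covered by $h$ balls of radius $2^i$, and it meets the supports of at most $h$ measures $\mu_Q$ of each height at least $i$. By~\eqref{eq:inv} at height $i+h$, it receives mass at most $2h^2$ from $\nu_{i+h}$. It receives at most $h^2$ from heights $i,\dots,i+h-1$. Its mass is therefore at most $3h^2$, both before and after the choices at height $i$.

Let $Q=(u,i)$. Every radius avoids the points outside $B(u,5\cdot2^i)$. Take a maximal $2^{i-h+1}$-packing of the heavy points in $B(u,5\cdot2^i)$. The balls of radius $2^{i-h}$ around its points are disjoint, lie in $B(u,8\cdot2^i)$, and have mass more than $h$ each. So the packing has at most $3h$ points. Hence, for (G1) and (G2), it suffices to avoid $4h+1$ sets of diameter at most $4\cdot2^{i-h}$. By Fact~\ref{fact:cut}(iii), this excludes a fraction at most $21(4h+1)2^{-h}\le1/4$ of the radii. By Lemma~\ref{lem:trace}, (G3) excludes at most another quarter.

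It remains to prove~\eqref{eq:inv}. If $x$ is not heavy, then $B(x,2^{i-h})$ had mass at most $h$ and gains at most $h$. If $x$ is heavy, then by (G2) all points of this ball have margin more than $7\cdot2^{i-h}$ for every cut of height $i$. The ball then gains nothing, and~\eqref{eq:inv} at height $i+1$ applies.
\end{proof}

Consequently, \emph{conditioned on any earlier choices, an event determined by $\rho_Q$ is at most twice as likely as under a uniformly random radius.}

\subsection{Constructing the Layout}

\para{The Hierarchy.}
For $0\le i\le L$, let $\Pi_i$ be the partition of $X$ in which two points are together if no chosen cut of height at least $i$ separates them. Its members are the \emph{height-$i$ clusters}. By Fact~\ref{fact:cut}(i), a height-$i$ cluster that meets the cell of $Q=(u,i)$ lies in $B(u,5\cdot2^i)\subseteq Z_Q$. Hence $\Pi_0$ consists of singletons. Also $\Pi_L=\{X\}$. By~\eqref{eq:h}, a height-$i$ cluster meets at most $h$ cuts of height $i-1$, so it splits into at most $2^h$ clusters of height $i-1$.

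A height-$i$ cluster is \emph{kept} if all height-$i$ cells that it meets belong to active nodes. We choose one of these nodes as its \emph{anchor}.

A cluster $C$ that is not kept does not split at the next height. Indeed, $C$ lies in the zone of an inactive node. This zone is a single cell of height $i-1-h$, and that cell is dominant. If a cut of height $i-1$ separated two of its points, they would have margin at most $6\cdot2^{i-1-h}$, contrary to (G1).

The kept clusters, each taken with its height, therefore form a tree with root $X$, singleton leaves, and at most $2^h$ children per vertex. The anchor of a child is a successor of the anchor $Q$ of its parent. Indeed, at each skipped height the child lies in the cell of one inactive node, and at the height of $Q$ it meets only cells of active nodes in $Z_Q$. The kept clusters are the parts of our layout.

\para{Portals and Links.}
For an edge $e=\{x,y\}$ of $F$, take a highest node $Q=(u,i)$ whose cut separates $x$ and $y$, and \emph{assign} $e$ to $Q$. From now on $j(e)$, $p(e)$, ``short'' and ``long'' refer to this node. Since $x$ and $y$ share a cluster of height $i+1$, we have $w(e)\le20\cdot2^i$ and $j(e)\ge-5$. Put $\ell(e):=i-p(e)$.

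To each kept cluster that contains $x$ but not $y$, the edge $e$ contributes the portal
\[ a_{\min\{\ell(e),\,i'\}}(x),\qquad\text{where $i'$ is the height of the cluster}, \]
and symmetrically for $y$. There are no other portals.

Whenever a part and its child both contain $x$ but not $y$, the part receives a \emph{vertical} link between the two portals contributed by $e$. The same is done for $y$. The cluster of height $i+1$ containing $x$ and $y$ splits, so it is kept. It receives a \emph{horizontal} link between the portals that $e$ contributes to its two children. Links with equal ends are omitted. Finally, within each part, we delete pairs of parallel links until every multiplicity is one or two.

Before these deletions, the graph of the layout is an edge-disjoint union of walks that covers all its vertices. There is one walk for each edge $\{x,y\}$ of $F$, and it joins the leaf copies of $x$ and $y$. So the graph is connected, and its degrees are even if $F$ is a tour. The deletions preserve both properties. The claimed points are exactly those of $V$.

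\begin{lemma}[Short Descriptions]\label{lem:labels}
If the constant $c_0$ is large enough, every kept cluster $C$, with its anchor $Q=(u,i)$ and portal set $P$, forms a label.
\end{lemma}
\begin{proof}
The set $C$ is the intersection of $Z_Q$ with one side of each chosen cut of height at least $i$. Suppose the node $Q'=(u',i')$ of such a cut does not reach $Q$. Then either $d(u,u')>30\cdot2^{i'}$ and the cut misses $Z_Q$, or $i'-J_{Q'}>i$ and the cut is a union of height-$i$ cells. So $C$ has the required form.

Let $D$ consist of the nodes $(a_l(x),l)$ with $\min\{\ell(e),i\}\le l\le i$, over all edges $e=\{x,y\}$ with $x\in C$ and $y\notin C$. We need only bound $|D|$. At most $h$ of its nodes have height $i$. Any other node comes from an edge $e$ with $\ell(e)<i$, assigned to some $Q'=(u',i')$ with $i'\ge i$. Then $i'<i+3J_{Q'}$ and $d(u,u')\le5\cdot2^i+w(e)+5\cdot2^{i'}\le30\cdot2^{i'}$. So $Q'$ is one of the $O(K_Q)$ nodes that reach $Q$.

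Fix such a $Q'$. By Lemma~\ref{lem:edges}, only $O(1)$ edges assigned to it have $j(e)<h$, and each contributes $O(g)$ nodes. Its other edges contribute $O(1)$ nodes of height above $i'-h$ in total. All their remaining nodes lie in $D(Q',\rho_{Q'})$ and have centers in $B(u,7\cdot2^i)$. Summed over $Q'$, the number of these remaining nodes is at most
\[ c_1(M+K_Q)\,\nu_i(B(u,7\cdot2^i))\le3h^2c_1(M+K_Q) \]
by Lemma~\ref{lem:load}. Altogether, $|D|=O(M+gK_Q)=O(M+K_Q^2)$.
\end{proof}

\subsection{Bounding the Weight}

Consider a vertical link of $e$ on the side of $x$, between a child of height $i''$ and its owner of height $i'$. Its ends differ, so $i''<\ell(e)$. It joins $a_{i''}(x)$ to $a_l(x)$, where $l:=\min\{\ell(e),i'\}$ is called its \emph{level}. Its weight is at most $2^{l+1}$, and the vertical links on one side of $e$ have distinct levels. The horizontal link of $e$ has weight at most $w(e)+2^{\ell(e)+2}$.

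\begin{lemma}[Long Edges]\label{lem:long}
The links of long edges have expected total weight at most $(1+O(\eps))W$.
\end{lemma}
\begin{proof}
Fix $e$ and a height $i$, and let $j$ be the value of $j(e)$ relative to that height. At most $2h$ nodes of height $i$ have a cut that can separate $e$. By Fact~\ref{fact:cut}, $e$ is assigned as a long edge to a given one of them with probability $O(2^{-j})$. In that case the weight of its links exceeds $w(e)$ by $O(2^{\ell(e)})=O(2^jw(e)\cdot\eps2^{-|j-g|})$. Summing over $i$, the expected excess is $O(\eps\,w(e))\sum_j2^{-|j-g|}=O(\eps\,w(e))$.
\end{proof}

For a node $v$ of height $l\ge0$, let $\chi(v)$ be the number of height-$l$ clusters that meet $X_v$. Put $\chi(v):=1$ if $l<0$.

\begin{lemma}[Patching]\label{lem:patch}
Counting each link at most twice per owner, the links of the short edges assigned to $Q=(u,i)$ have total weight $O(\Lambda_Q)$, where
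\[ \Lambda_Q:=\sum_{j\ge j_Q^*}2^{i-j}\sum_{v\in\cB_j}\chi(v). \]
\end{lemma}
\begin{proof}
All these edges $e=\{x,y\}$ have $\ell(e)=\ell:=i-j^*_Q$ and $w(e)\le2^\ell$. We distinguish three kinds of links.

\emph{Vertical links of level below $i-j(e)$.} For one edge $e$, these weigh $O(2^{i-j(e)})$ in total. Charge them to the node of $\cB_{j(e)}$ whose cell contains $x$. By Lemma~\ref{lem:edges}, each node is charged by $O(1)$ edges.

\emph{Vertical links of level $l\ge i-j(e)$.} Charge such a link, on the side of $x$ say, to $v=(a_l(x),l)$. By~\eqref{eq:inB}, $v\in\cB_{i-l}$. The owner is the lowest kept cluster of height at least $l$ that contains $x$. It is determined by the height-$l$ cluster of $x$, so for a given $v$ there are at most $\chi(v)$ owners. One end of the link is the center of $v$. For a given owner, the other end has $O(1)$ possibilities, since there are at most $2^h$ children and each meets at most $h$ cells of its own height. So $v$ is charged for $O(\chi(v))$ links, each of weight $O(2^l)$.

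\emph{Horizontal links.} Such a link weighs at most $5\cdot2^\ell$. Charge it to $v=(a_\ell(x),\ell)\in\cB_{j^*_Q}$. Again there are at most $\chi(v)$ owners. Each end is either a point of $N_\ell$ within distance $5\cdot2^\ell$ of $a_\ell(x)$, or one of the $O(1)$ points determined by the owner as above. So $v$ is charged for $O(\chi(v))$ links.
\end{proof}

\begin{lemma}\label{lem:chi}
For $j\ge h$ and a node $v$ of depth $j$ relative to $Q$, we have $\E[\mathbf{1}_{v\in\cB_j}\,\chi(v)]=O(2^{-\min\{j,J_Q\}})$.
\end{lemma}
\begin{proof}
Let $l$ be the height of $v$. For $Q'$ of height $i'\ge l$, let $I_{Q'}$ indicate that its chosen cut separates two points of $X_v$. Then
\[ \mathbf{1}_{v\in\cB_j}\,\chi(v)\le2\cdot\mathbf{1}_{v\in\cB_j}\prod_{Q'\ne Q}(1+I_{Q'}). \]
At most $h$ nodes $Q'$ of each height can have $I_{Q'}=1$, and this requires $i'-l<J_{Q'}$. By Fact~\ref{fact:cut} and Lemma~\ref{lem:load}, conditioned on any earlier choices, $I_{Q'}=1$ has probability $O(2^{l-i'})$, and $v\in\cB_j$ has probability $O(2^{-\min\{j,J_Q\}})$. Each factor above is a function of a different radius. Taking conditional expectations from the last choice to the first gives the bound $O(2^{-\min\{j,J_Q\}})\prod_{s\ge0}(1+O(2^{-s}))^h$. The product converges.
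\end{proof}

\begin{lemma}[Short Edges]\label{lem:short}
$\sum_Q\E[\Lambda_Q]=O(\eps W)$.
\end{lemma}
\begin{proof}
Fix $Q=(u,i)$, and write $J=J_Q$. By Lemma~\ref{lem:chi}, a term of $\Lambda_Q$ with $j<J$ has expectation $O(2^{i-j}t_j)$. By Lemma~\ref{lem:stop}(b), these terms total $O(\eps W)$ over all $Q$.

For the terms with $j\ge J$, let $\omega(z)$ be the total weight of the edges of $F$ at $z$, so that $\omega(X)=2W$. Let $V_Q$ be the set of points of $V$ that have margin at most $3\cdot2^{i-J}$ for some radius satisfying (G1). This set is not random. Let $n_j$ be the number of cells of depth $j$ that meet $V_Q$. By Lemma~\ref{lem:chi}, the terms with $j\ge J$ have total expectation $O(2^{-J}\sum_{j\ge J}2^{i-j}n_j)$. We may assume $V_Q\neq\emptyset$.

Let $x\in V_Q$. For a suitable radius satisfying (G1), all points of $B(x,2^{i-J})$ have margin at most $4\cdot2^{i-h}$. So this ball lies in $Y_Q$ and misses $x_0$. For $j\ge J$, follow a path of $F$ from $x$ to $x_0$ until it first leaves $B(x,2^{i-j})$. This shows $\omega(B(x,2^{i-j}))\ge2^{i-j}$. Choose one such ball for each of the $n_j$ cells. By~\eqref{eq:h}, no point lies in more than $h$ of them. Hence
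\[ 2^{i-j}n_j\le h\,\omega(Y_Q),\qquad n_j\le m_Q,\qquad 2^{i-J}\le\omega(Y_Q). \]
Use the first bound for the first $\lceil\log(m_Q+2)\rceil$ values of $j$, and the other two for the rest. This gives $\sum_{j\ge J}2^{i-j}n_j=O(\omega(Y_Q)\log(m_Q+2))$. Since $2^{-J}\le\eps\log^{-3}(m_Q+2)$, the sum over all $Q$ is at most
\[ O(\eps)\sum_{z\in X}\omega(z)\sum_{Q:z\in Y_Q}\log^{-2}(m_Q+2)=O(\eps W), \]
by Lemma~\ref{lem:precision}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
By Lemma~\ref{lem:labels} and the discussion preceding it, every outcome is a feasible layout that claims exactly $V$. By Lemmas~\ref{lem:long}, \ref{lem:patch} and~\ref{lem:short}, its expected weight is at most $(1+O(\eps))W$.
\end{proof}

\section{Searching for a Layout: Dynamic Program}\label{sec:dp}

Two partitions of a set $U$ \emph{fit} if their join is $\{U\}$. We use the following result of Bodlaender, Cygan, Kratsch and Nederlof.

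\begin{proposition}[\cite{BCKN}]\label{prop:rank}
Given a list $\mathcal{A}$ of weighted partitions of a set $U$, one can deterministically compute, in time $|\mathcal{A}|\,2^{O(|U|)}$, a sublist of size at most $2^{|U|}$ with the following property. For every partition $\sigma$ of $U$, the least weight of a member that fits $\sigma$ is the same in the sublist as in $\mathcal{A}$.
\end{proposition}

\para{Entries of the DP.}
A layout is \emph{open} if every component of its graph contains a portal of its root and, for $\PCTSP$, every vertex of odd degree is such a portal. An empty graph is allowed.

For each label $(Q,C,P)$ and each $O\subseteq P$, we store a list of open layouts with this root label and with set of odd vertices $O$. For $\PCSTP$, the set $O$ is ignored. Each layout is recorded by back pointers, by the partition that its components induce on $P$, and by its \emph{value}: its weight plus the penalties of the unclaimed points of $C$. At a leaf $\{x\}$, the value is $0$ if $P=\{x\}$ and $\pi(x)$ if $P=\emptyset$.

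\para{Evaluating an Entry.}
Process the active nodes by increasing height. For a label $(Q,C,P)$, enumerate all tuples of child labels allowed by Definition~\ref{def:layout}. For one tuple, let $U$ be the resulting bag. We maintain lists of valued partitions of $U$, one for each set of odd vertices, starting with the partition into singletons at value $0$.
\begin{compactitem}
\item[1.] For each child in turn, combine every current record with every record of the child. Join the partitions, add the values, and take the symmetric difference of the odd sets.
\item[2.] For each pair of points of $U$ in turn, add zero, one or two links between them.
\item[3.] A record with exactly one block and no odd vertex describes a feasible layout. Add $\pi(X\setminus C)$ to its value, and note it as a \emph{candidate}.
\item[4.] Take the records whose blocks all meet $P$ and whose odd vertices lie in $P$. Restrict their partitions to $P$, and add them to the lists of $(Q,C,P)$.
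\end{compactitem}
After each child, after each pair, and after Step~4, shrink every list by Proposition~\ref{prop:rank}. Over an empty ground set, keep one cheapest record.

\begin{lemma}[Correctness]\label{lem:correct}
The cheapest candidate is a cheapest feasible layout among those that claim at least two points, or is cheaper still.
\end{lemma}
\begin{proof}
Take a feasible layout claiming at least two points. The sub-layout at a non-root part is open, unless that part has no portals and its sub-layout contains the entire graph. In the latter case we pass to the sub-layout, which has the same cost. So assume that all proper sub-layouts are open.

Follow the steps that assemble this layout. Whenever a list is shrunk, the piece assembled so far meets the rest of the graph only in the current ground set, $U$ or $P$. If this set is empty, so is the graph of the piece, and any retained record can replace it. Otherwise the rest of the graph induces a partition $\sigma$ of the ground set, and the piece fits $\sigma$. By Proposition~\ref{prop:rank}, some retained piece with the same odd set and no larger value also fits $\sigma$. Substituting it leaves a feasible layout of no larger cost, and leaves the parts still to be assembled unchanged. Continuing in this way, we reach a candidate in Step~3 at the root.
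\end{proof}

\begin{lemma}[Running Time]\label{lem:time}
The dynamic program takes time $O(nL)+2^{O(M)}n$.
\end{lemma}
\begin{proof}
Cell sizes, dominant cells, the values $J_Q$, active nodes and successors are computed in time $O(nL)$ from the net tree and the neighbor lists. To find the nodes that reach each active node, every $Q'$ with $m_{Q'}\ge1$ enumerates the $2^{O(J_{Q'})}$ nodes it reaches, and every active node inspects the $3g$ heights above it. As in Lemma~\ref{lem:sum}, this takes time $2^{O(M)}n$.

Number the points in depth-first order of the net tree, so that cells are intervals. A cluster at $Q$ is a union of $2^{O(K_Q)}$ cells of depth $K_Q$. Its penalty is found from prefix sums, and we test whether child clusters partition it by sorting intervals.

Let $K$ be the largest $K_{Q'}$ among $Q$ and its successors. There are $2^{O(M+K^2)}$ choices of a label at $Q$ together with child labels. Each bag has $O(M+K^2)$ points, so each choice takes time $2^{O(M+K^2)}$. A node is a successor of at most $h$ nodes, so Lemma~\ref{lem:sum} bounds the total.
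\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:quota}]
Return the better of the cheapest candidate and the best single-point solution. If an optimal solution visits a set $V$ of at least two points, then Theorem~\ref{thm:struct} and Lemma~\ref{lem:correct} give cost at most $(1+O(\eps))\OPT$. The rescaled instances are disjoint, and $nL=O(n\log n+nM)$. So Lemma~\ref{lem:time} gives the stated time.

With a quota, restrict the minimum defining $\beta$ to components of reward at least $q$, and add up rewards when merging points. Index every list also by the claimed reward, capped at $q$, and accept only candidates and single points that meet the quota. Step~1 becomes slower by a factor $O(q^2)$. The analysis is unchanged, because the layout of Theorem~\ref{thm:struct} claims exactly $V$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

Gap-ETH~\cite{Dinur,MR} asserts that, for some $\delta>0$, no $2^{o(N)}$-time algorithm distinguishes satisfiable $3$-CNF formulas with $N$ variables and $O(N)$ clauses from those in which every assignment violates a $\delta$ fraction of the clauses. The reductions of Papadimitriou and Yannakakis~\cite{PY} have linear size. So Gap-ETH gives constants $\Delta$ and $\gamma>0$ such that the vertex cover number $\vc(G)$ of $N$-vertex graphs of maximum degree $\Delta$ cannot be approximated within $1+\gamma$ in time $2^{o(N)}$. We may assume that $G$ is connected, so $\vc(G)\ge(N-1)/\Delta$.

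For integer $k$, lower bounds with the same exponent were proved in~\cite{KNW} for Euclidean TSP and rectilinear Steiner tree. Exact TSP in non-integer dimension was studied in~\cite{SSS}. To treat all real $k>1$, we route $G$ through a Bene\v{s} network~\cite{Benes} whose wires are pinched together, in the spirit of Laakso's spaces~\cite{Laakso}. The notation of this section is independent of the previous ones.

\para{The Host Space.}
Let $m:=\lceil\log N\rceil$. For $1\le j\le m$, put
\[ r_j:=4\cdot2^{j/(k-1)},\qquad \tau_j:=\sum_{j'=1}^{j}\lceil r_{j'}\rceil,\qquad \phi_j(t):=\min\bigl\{r_j,\ 1+\bigl||t|-\tau_j\bigr|\bigr\}. \]
Then $\tau_m=O(N^{1/(k-1)})$. The host consists of the pairs $(t,\sigma)$, where $t$ is an integer with $|t|\le\tau_m$ and $\sigma\in\{0,1\}^m$. Its metric is
\[ d_0((t,\sigma),(t',\sigma')):=\max\Bigl\{|t-t'|,\ \max_j|\sigma_j\phi_j(t)-\sigma'_j\phi_j(t')|\Bigr\}. \]
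Changing $t$ by one, or flipping bit $j$ when $|t|=\tau_j$, is a move of length $1$.

\begin{lemma}\label{lem:host}
The host satisfies~\eqref{eq:pack} with $\kappa=96$, and its balls of radius $4$ have at most $144$ points.
\end{lemma}
\begin{proof}
Consider a ball of radius $R$ around $(t_0,\sigma)$. If a bit $j$ with $r_j>R$ is not constant on the ball, then $||t_0|-\tau_j|\le2R$. These $\tau_j$ are more than $R$ apart, so there are at most four such bits. As every $r_j$ exceeds $4$, the second claim follows.

At most $(k-1)\log(R/\rho)+1$ bits have $\rho<r_j\le R$. Cover the range of $t$ by at most $3R/\rho$ intervals of length $\rho$. Two points in the same interval that agree on all bits with $r_j>\rho$ are within distance $\rho$. So a $\rho$-packing in the ball has at most $3(R/\rho)\cdot2^4\cdot2(R/\rho)^{k-1}$ points.
\end{proof}

\para{Routing the Graph.}
By Bene\v{s}'s theorem, every permutation of $\{0,1\}^m$ is a product of $2m$ permutations, each altering only one bit, the bits being $m,\dots,1,1,\dots,m$ in this order. Apply them at $t=-\tau_m,\dots,-\tau_1,\tau_1,\dots,\tau_m$, and then return to $t=-\tau_m$ without flipping bits. This realizes the permutation by walks of $O(\tau_m)$ unit moves, which together visit each host point at most three times.

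Place the vertices of $G$ at distinct points $(-\tau_m,\sigma)$. Split the edges into $2\Delta$ matchings, and route each matching as above. Repeat a point where necessary so that every walk has an odd number of steps. We obtain a subdivision $G'$ of $G$ with $N'=O(N^{k/(k-1)})$ vertices and
\[ \vc(G')=\vc(G)+(N'-N)/2 . \]
Its vertices are placed in the host, $O(\Delta)$ per point, with adjacent vertices within distance $1$.

\para{From Graphs to Metrics.}
Below we build a graph $H$ with edge lengths in $[1,2)$. It has $O(\Delta)$ points for each vertex of $G'$, placed at that vertex, and $O(1)$ points for each edge of $G'$, placed at one of its ends. Points adjacent in $H$ are placed within distance $2$. For distinct points $x,y$ of $H$, let $d_1(x,y)$ be the length of the edge between them, or $2$ if there is none. This is a metric, and so is $d:=\max\{d_0/2,\,d_1\}$. Under $d$, edges of $H$ keep their lengths, and all other pairs are at distance at least $2$.

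For $\rho\ge2$, a $\rho$-packing of $d$ is a $2\rho$-packing of the host. For $\rho<2$, cover a ball of radius $R$ by at most $96\max\{1,R/2\}^k$ balls of radius $2$, each of which has $O(\Delta^2)$ points by Lemma~\ref{lem:host}. Hence $d$ satisfies~\eqref{eq:pack} with a constant $\kappa$ that does not depend on $k$.

\para{Steiner Tree.}
This gadget follows Bern and Plassmann~\cite{BP}. Create a terminal $b_v$ and a Steiner point $s_v$ for each vertex $v$ of $G'$, and a terminal $t_e$ for each edge $e$. The edges of $H$ have length $1$. They are $b_vs_v$ for each $v$, and $b_ub_v$, $s_ut_e$, $s_vt_e$ for each $e=uv$. Let $T$ be the set of terminals.

A vertex cover $S$ gives a tree of weight $|T|-1+|S|$. Conversely, root a Steiner tree at some $b_v$, and let $S$ be the set of vertices whose Steiner points it uses. Each non-root point pays at least $1$ for its parent edge, and $t_e$ pays at least $2$ if $S$ does not cover $e$. So the optimum is $|T|-1+\vc(G')$.

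\para{TSP.}
We use the cover-testing gadget of Garey and Johnson~\cite{GJ}. For each edge $uv$ of $G'$, create two new paths $u_1\cdots u_6$ and $v_1\cdots v_6$, called its \emph{sides}, and add the edges $u_3v_1$, $v_3u_1$, $u_4v_6$, $v_4u_6$. For each vertex $v$, join its sides end to end into one \emph{chain}.

Next, take a closed walk that traverses each edge of a spanning tree of $G'$ twice. Create a \emph{backbone} cycle with two consecutive points for each visit to a vertex. For each $v$, choose one of its pairs $p_v,q_v$, and join these to the two ends of the chain of $v$ by \emph{entry edges} of length $9/8$. All other edges have length $1$. Let $n$ be the number of points.

Given a vertex cover $S$, start from the backbone and, for each $v\in S$, replace $p_vq_v$ by a passage along the chain of $v$. In the gadget of an edge $uv$ with $u\notin S$, this passage runs $v_1v_2v_3u_1\cdots u_6v_4v_5v_6$. The resulting tour has length $n+|S|/4$.

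Conversely, suppose a tour uses $I$ entry edges and $D$ non-edges of $H$. Its length is at least $n+I/8+D$. Call a gadget \emph{intact} if none of these non-edges touches it. In an intact gadget, the tour uses both edges at each of $u_2,u_5,v_2,v_5$. It uses either $u_3u_4$ or both of $u_3v_1,u_4v_6$, and symmetrically. Hence the two edges of $H$ that leave the gadget from one side are used together or not at all. They are used for at least one side, since the tour is connected.

Let $S$ consist of the vertices whose two entry edges are both used, and the ends of all edges whose gadgets are not intact. Then $|S|\le I/2+4D$. Suppose an edge $uv$ had $u,v\notin S$. Its gadget is left from the side of $u$, say. All gadgets at $u$ are intact, so this propagates along the chain of $u$ to both entry edges, a contradiction. Thus $S$ is a vertex cover, and the tour has length at least $n+|S|/4$. The optimum is therefore $n+\vc(G')/4$.

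\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Both instances have $O(N^{k/(k-1)})$ points and optimum $O(N^{k/(k-1)})$. Take $\eps=cN^{-1/(k-1)}$ for a small constant $c>0$. A $(1+\eps)$-approximation determines $\vc(G)$ up to an additive error $O(cN)\le\gamma\,\vc(G)$. A running time of $2^{o(1/\eps^{k-1})}n^{O(1)}$ would be $2^{o(N)}$, contradicting Gap-ETH.
\end{proof}

\end{document}
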